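\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\A{\mathcal A}
\newcommand\DD{\mathcal D}
\newcommand\PP{\mathcal P}
\newcommand\TT{\mathcal T}
\newcommand\QQ{\mathcal Q}
\newcommand\MM{\mathcal M}
\newcommand\ZZ{\mathcal Z}
\newcommand\BA{\mathbf A}
\newcommand\BE{\mathbf E}
\newcommand\Aff{\mathbb A^1}
\newcommand\BQ{\mathbb Q}
\newcommand\BC{\mathbb C}
\newcommand\BZ{\mathbb Z}
\newcommand\BF{\mathbb F}
\newcommand\Qb{\overline{\mathbb Q}}
\newcommand\kk{\Bbbk}
\newcommand\one{\mathbf 1}
\newcommand\ot{\otimes}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Irr{Irr}
\DeclareMathOperator\FPdim{FPdim}
\DeclareMathOperator\Sk{Sk}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\id{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
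\newtheorem{cor}[thm]{Corollary}
\newtheorem{q}[thm]{Question}
\newtheorem*{TI}{Theorem I}
\newtheorem*{TII}{Theorem II}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Galois symmetry of conformal blocks in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an arbitrary modular category, the adjoint of each irreducible quantum representation of a mapping class group is shown to be a summand of a compatible system of $\ell$-adic sheaves on the moduli space of curves over $\BQ$. The system has rational Frobenius polynomials, is pure of weight zero, and is de Rham. The proof rests on a theorem which rebuilds a modular category from the branching rules of its braid group representations. It implies that the Galois conjugates and the companions of quantum representations of surface braid groups are again quantum representations.
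\end{abstract}

\maketitle

\section*{Introduction}

A modular category, such as the module category of a rational conformal field theory, determines projective representations of the mapping class groups of all surfaces. These \emph{quantum representations} are the monodromy of the conformal blocks over the moduli spaces of curves. For the torus their arithmetic is understood. The kernel is a congruence subgroup by Ng and Schauenburg \cite{NS}, and Dong, Lin and Ng \cite{DLN} established the congruence property and Galois symmetry for all linear liftings. The genus one blocks therefore come from a modular curve, which has a model over a cyclotomic field. In particular they carry an action of an absolute Galois group, with Frobenius eigenvalues that do not depend on an auxiliary prime $\ell$.

For other surfaces the image is usually infinite \cite{Fu}, so no finite cover can play the part of the modular curve. A Galois symmetry in all genera has nevertheless been expected since the work of Drinfeld \cite{Dr1} and Degiovanni \cite{Deg}. Its strongest form is that conformal blocks come from the cohomology of algebraic varieties. For simple Lie algebras there are such constructions in genus zero \cite{SV,BFM}. For a general modular category there is no candidate variety. The closest results are due to Godfard. He proved that conformal blocks are semisimple \cite{G1}, that they support variations of Hodge structure \cite{G2}, and that they are quasi-geometric \cite{G3}, as conjectured by Etingof and Varchenko \cite{EV}. These results concern the Betti, Hodge and de Rham realizations. This paper supplies the $\ell$-adic realizations and proves their independence of $\ell$.

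Let $Z$ be a smooth geometrically connected variety over $\BQ$. We call a local system $\BE$ of $\BQ$-vector spaces on $Z(\BC)$ a \emph{compatible system of weight zero} if for every prime $\ell$ the local system $\BE\ot\BQ_\ell$ comes from a lisse sheaf $\BE_\ell$ on $Z$, and the following conditions hold.
\begin{enumerate}
\item[(A1)] For any primes $\ell,\ell'$, the sheaves $\BE_\ell$ and $\BE_{\ell'}$ extend to a smooth model of $Z$ over some $\BZ[1/M]$. At each closed point of the model their Frobenius polynomials are equal, lie in $\BQ[T]$, and have all their roots on the unit circle.
\item[(A2)] The stalk of $\BE_\ell$ at any point of $Z$ over a finite extension of $\BQ_\ell$ is a de Rham representation.
\end{enumerate}

A \emph{framed point} of a curve is a point with a non-zero tangent vector. For $n\ge1$ and $2g+n\ge2$, let $\MM_g^n$ be the moduli space of smooth projective curves of genus $g$ with $n$ distinct ordered framed points. It is a smooth variety over $\BQ$. The fundamental group $\Gamma_g^n$ of $\MM_g^n(\BC)$ is the mapping class group of a surface with $n$ boundary components.

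\begin{TI}
Let $\A$ be a modular category over $\BC$, and $W$ an irreducible constituent of a quantum representation of $\Gamma_g^n$ associated with $\A$, for any labels on the boundary. Then $\End(W)$ is a direct summand of $\BE\ot\BC$, where $\BE$ is a compatible system of weight zero on $\MM_g^n$. One can choose $\BE$ to depend only on $g$, $n$ and the rank of $\A$.
\end{TI}

The passage from $W$ to $\End(W)$ removes the projective anomaly. Closed surfaces are included by taking $n=1$ and the unit label.

Theorem I is derived from a more precise statement on the framed braid group $B_n(\Sigma)$ of a closed surface $\Sigma$ of genus $g$. By a \emph{pair} $(\A,X)$ we mean a modular category $\A$ with an object $X$ in which every simple object occurs. Its \emph{size} is $\dim\End(X)$. The group $B_n(\Sigma)$ acts linearly on the space of conformal blocks with $n$ points labelled $X$. Let $\QQ_r(\Sigma,n)$ be the set of irreducible constituents of these representations, for all pairs of size at most $r$. This set is finite by the rank-finiteness theorem \cite{BNRW}. Let $\BA_{r,n}$ be the image of $\BQ[B_n(\Sigma)]$ in $\prod_{W\in\QQ_r(\Sigma,n)}\End(W)$. The group $\Gamma_g^n$ acts on $B_n(\Sigma)$ and on $\BA_{r,n}$, so $\BA_{r,n}$ is a local system of semisimple $\BQ$-algebras on $\MM_g^n(\BC)$.

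\begin{TII}
Let $r\ge1$.
\begin{enumerate}
\item[(i)] For every prime $\ell$, the members of $\QQ_r(\Sigma,n)$ over $\Qb_\ell$ extend continuously to the profinite completion of $B_n(\Sigma)$. They are permuted by the \'etale fundamental group of the $\BQ$-variety $\MM_g^n$.
\item[(ii)] The resulting actions on $\BA_{r,n}\ot\BQ_\ell$ make $\BA_{r,n}$ a compatible system of weight zero.
\end{enumerate}
\end{TII}

Thus the modular categories of bounded rank attach a rational compatible system of Galois representations to every framed pointed curve over a number field. The algebra $\BA_{r,n}$ is a semisimple counterpart of the unipotent quotients of group algebras studied by Deligne \cite{De3}.

That rigidity leads to Galois descent is an idea of Simpson \cite{Si}; Marin \cite{Ma} applied rigidity to the Burau representation in this way. Our use of companions and counting follows Esnault and Groechenig \cite{EG}. However, a single quantum representation need not be rigid. Only the whole family is, together with its gluing isomorphisms, and this is the rigidity that Godfard uses. Companions are defined only up to isomorphism, so they do not carry the gluing isomorphisms along. Our main tool, Theorem \ref{t:rec}, shows that a modular category can be rebuilt without them. It is in the spirit of the reconstruction of Kazhdan and Wenzl \cite{KW} in type $A$, and uses the rigidity criterion of Etingof and Penneys \cite{EP}.

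We do not prove that conformal blocks are of geometric origin in characteristic zero. Theorem I reduces this, for $\End(W)$, to the relative Fontaine--Mazur conjecture of Liu and Zhu \cite{LZ}, and gives it along all curves in large characteristic (Corollary \ref{c:p}). Also, independence of $\ell$ is proved for all categories of bounded rank together, and not for each category separately.

Section \ref{s:basics} fixes notation and states Theorem \ref{t:rec}. In Section \ref{s:galois} we assume this theorem and deduce Theorem II. Sections \ref{s:neutral} and \ref{s:rec} contain its proof, which is independent of Section \ref{s:galois}. Theorem I is proved in Section \ref{s:mcg}.

\section{Basics of quantum representations}\label{s:basics}

Throughout, $\kk$ and $\kk'$ are algebraically closed fields of characteristic zero. We fix a subfield $K\subset\BC$. A \emph{variety} is a smooth, geometrically connected, quasi-projective $K$-scheme $Y$, and $\pi(Y)$ denotes $\pi_1(Y(\BC))$. We also fix a projective curve $\Sigma$ of this kind. The letter $S$ stands for either $\Sigma$ or $\Aff$.

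\subsection{Framed braids and cabling}
Let $C_n(S)$ be the variety of unordered sets of $n$ framed points of $S$ with distinct underlying points. Put $B_n(S)=\pi(C_n(S))$ and $B_n=B_n(\Aff)$. The configurations in $\Aff$ with all vectors equal to $\partial/\partial z$ give the Artin group $Br_n\subset B_n$. Scaling a rational configuration defines a morphism $\mathbb G_m\to C_n(\Aff)$, which sends a generator of $\pi(\mathbb G_m)$ to the central full twist $\tau_n\in B_n$.

Let $\mathbf m=(m_1,\dots,m_j)$ be positive integers with sum $n$. Let $Y_{\mathbf m}(S)$ be the variety of $j$ distinct framed points of $S$, the $i$-th one decorated by a point of $C_{m_i}(\Aff)$, modulo the permutations preserving $\mathbf m$. Replacing each framed point by a small copy of its decoration defines the \emph{cabling homomorphism}
$$c_{\mathbf m}:\pi(Y_{\mathbf m}(S))\to B_n(S).$$
We refer to these small copies as \emph{clusters}.

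\subsection{Modular categories}\label{ss:mod}
We refer to \cite{BK,Tu} for modular categories and their topological field theories. We write $c$ for the braiding, $c^2$ for the double braiding, $\theta$ for the twist, and $X^n$ for $X^{\ot n}$. The twist has finite order.

Let $(\A,X)$ be a pair over $\kk$. The group $B_n$ acts on $X^n$, with $\tau_n$ acting as $\theta_{X^n}$. Let $\Irr(X,\Aff,n)$ be the set of irreducible constituents of the spaces $\Hom(Y,X^n)$, $Y\in\A$. Let $V(Y_1,\dots,Y_n)$ be the space of conformal blocks on $\Sigma(\BC)$ with framed points labelled $Y_1,\dots,Y_n$, and put $V_n=V(X,\dots,X)$. Ribbon graphs in $\Sigma(\BC)\times[0,1]$ act linearly on these spaces. In particular $B_n(\Sigma)$ acts on $V_n$. Let $\Irr(X,\Sigma,n)$ be the set of its irreducible constituents.

Godfard \cite{G1} proved that the braid group representations of a braided fusion category, and the mapping class group representations of a modular category, are semisimple. Semisimplicity passes to normal subgroups and to overgroups of finite index. Hence $\Hom(Y,X^n)$ and $V_n$ are semisimple representations of $B_n$ and $B_n(\Sigma)$ respectively.

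Let $\QQ_r(S,n)_\kk$ be the union of the sets $\Irr(X,S,n)$ over all pairs of size at most $r$. There are finitely many such pairs \cite{BNRW}, and they are defined over $\Qb$ \cite{ENO}. So $\QQ_r(S,n)_\kk$ is finite, and extension of scalars identifies it with $\QQ_r(S,n)_{\Qb}$. The latter is stable under conjugation of the coefficients. Therefore
\begin{equation}\label{e:blocks}
\BA_{r,n}\ot\kk=\prod_{W\in\QQ_r(\Sigma,n)_\kk}\End(W).
\end{equation}

\subsection{Skein categories}\label{ss:skein}
Let $\DD$ be a linear braided monoidal category with a twist, not necessarily rigid. The objects of $\Sk(\DD)$ are finite sets of framed points of $\Sigma(\BC)$ labelled by objects of $\DD$. Morphisms are linear combinations of $\DD$-labelled ribbon graphs in $\Sigma(\BC)\times[0,1]$ whose strands run upwards. They are taken modulo isotopy and the relations which hold in $\DD$ inside a product of a disc and an interval. If $\DD$ is ribbon, cups and caps can be drawn as coupons, and this is the usual skein category.

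If $\DD$ is modular, the additive idempotent completion of $\Sk(\DD)$ is the category of finite-dimensional vector spaces \cite{KT}. Consequently, any two non-zero linear functors from $\Sk(\DD)$ to vector spaces annihilate the same morphisms.

\subsection{Transports}
The next definition isolates what Galois conjugation and the passage to companions have in common.

\begin{defn}
A \emph{transport} from $\kk$ to $\kk'$ consists of two pieces of data. The first is a class of finite-dimensional semisimple $\kk$-representations of $\pi(Y)$ for each variety $Y$, called \emph{admissible}. The second is a map $W\mapsto W'$ from their isomorphism classes to those of semisimple $\kk'$-representations of the same group. We require:
\begin{enumerate}
\item[(T1)] Trivial representations are admissible. Admissibility is preserved by direct sums, summands, tensor products, and pullbacks along $K$-morphisms. A representation of $\pi(Y)$ is admissible if its pullback to a dense open subvariety is.
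\item[(T2)] The map $W\mapsto W'$ preserves dimensions, trivial representations, direct sums, tensor products, and pullbacks along $K$-morphisms. It sends irreducibles injectively to irreducibles.
\end{enumerate}
\end{defn}

A transport is not assumed to act on morphisms between representations.

\begin{lem}\label{l:cable}
Let $W$ be an admissible representation of $B_n(S)$ on which the full twists of the clusters of $\mathbf m$ have finite order. Then $c_{\mathbf m}^*W$ is admissible, and $(c_{\mathbf m}^*W)'\cong c_{\mathbf m}^*(W')$.
\end{lem}

\begin{proof}
First order all the points. Let $C$ be the variety of $j$ distinct ordered framed points $x_1,\dots,x_j$, and $TS$ the total space of the tangent bundle. Embed $C$ in $C\times(TS)^n$ by repeating the zero vector at $x_i$ exactly $m_i$ times. The framings identify the normal bundle with $C\times(T\Aff)^n$. Form the deformation to the normal cone, which is smooth over the $t$-line. In the fibres over $t\ne0$ keep the locus where the $n$ vectors form a framed configuration in $S$. In the fibre over $t=0$ keep the locus where each group of $m_i$ vectors forms a framed configuration in $\Aff$. This defines an open subset.

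Choose $N$ such that the $N$-th powers of the cluster twists act trivially on $W$. Pull the open subset back along $t\mapsto t^N$, and divide by the permutations, which act freely. We obtain a variety $\overline U$ whose fibre over $0$ is $Y=Y_{\mathbf m}(S)$, and a morphism $f:U=\overline U\setminus Y\to C_n(S)$.

Pushing loops in $Y$ to small positive $t$ gives a homomorphism $\pi(Y)\to\pi(U)$. It lifts $\pi(Y)\to\pi(\overline U)$, and its composite with $f$ is $c_{\mathbf m}$. The kernel of the surjection $\pi(U)\to\pi(\overline U)$ is normally generated by a loop around $t=0$, and $f$ sends this loop to the $N$-th power of the product of the cluster twists. Hence $f^*W=\overline W|_U$ for a representation $\overline W$ of $\pi(\overline U)$, and $\overline W|_Y=c_{\mathbf m}^*W$. Both are admissible by (T1). By (T2) we have $\overline W{}'|_U\cong f^*W'$, and so $c_{\mathbf m}^*W'\cong\overline W{}'|_Y\cong(c_{\mathbf m}^*W)'$.
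\end{proof}

The condition on twists holds for all members of $\Irr(X,S,n)$. We can now state our main tool.

\begin{thm}\label{t:rec}
Let $(\A,X)$ be a pair over $\kk$. Suppose a transport from $\kk$ to $\kk'$ is given for which the members of $\Irr(X,S,n)$ are admissible, for both choices of $S$ and all $n$. Then there is a pair $(\A',X')$ over $\kk'$ of the same size such that $W'\in\Irr(X',S,n)$ whenever $W\in\Irr(X,S,n)$.
\end{thm}

\section{Galois symmetry and independence of $\ell$}\label{s:galois}

In this section we deduce Theorem II from Theorem \ref{t:rec}. Let $Z=\MM_g^n$, let $K$ be its function field, and embed an algebraic closure $\overline K$ in $\BC$. Let $\Sigma$ be the generic curve, and $x\in C_n(\Sigma)(K)$ its marked configuration. Fix a smooth model $\ZZ$ of $Z$ over some $\BZ[1/M]$.

\subsection{Galois conjugation}
The profinite completion $\hat\pi(Y)$ is the \'etale fundamental group of $Y_{\overline K}$. We call a $\Qb_\ell$-representation of $\pi(Y)$ \emph{continuous} if it extends continuously to $\hat\pi(Y)$. Equivalently, its matrices are integral in some basis. Call $\ell$ \emph{good} if all members of $\QQ_r(S,m)_{\Qb_\ell}$ are continuous, for both $S$ and all $m$.

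In the standard bases given by trivalent graphs, braids act by matrices over the ring generated by the finitely many structure constants of $\A$ and the inverses of the dimensions of its simple objects. This ring does not depend on $m$. Hence almost all primes are good.

\begin{prop}\label{p:gal}
If $\ell$ is good, then $\Gal(\overline K/K)$ permutes $\QQ_r(S,m)_{\Qb_\ell}$.
\end{prop}

\begin{proof}
Declare the continuous semisimple representations admissible. Pullbacks of semisimple local systems along morphisms of smooth quasi-projective varieties are semisimple \cite{Mo}, so (T1) holds. An element $\sigma\in\Gal(\overline K/K)$ acts on each $\hat\pi(Y)$ by an outer automorphism, compatibly with $K$-morphisms. Thus twisting by $\sigma$ is a transport, and Theorem \ref{t:rec} applies.
\end{proof}

\subsection{Companions}
Let $Y_0$ be smooth and geometrically connected over a finite field of characteristic $p$, and let $\iota:\Qb_{\ell_0}\to\Qb_\ell$ be a field isomorphism, with $\ell_0,\ell\ne p$. We use the following results of Lafforgue \cite{La}, Deligne \cite{De2,De5} and Drinfeld \cite{Dr2}.

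Every irreducible lisse Weil sheaf on $Y_0$ is a constant twist of an \'etale sheaf which is pure of weight zero. Pure sheaves are geometrically semisimple. Every semisimple $\Qb_{\ell_0}$-Weil sheaf has a unique semisimple \emph{companion} over $\Qb_\ell$, whose Frobenius polynomials are obtained by applying $\iota$. Companions preserve irreducibility. They also preserve tameness, by \cite[Thm. 9.8]{De1} for curves and then \cite{KS}; see \cite{EG}.

An irreducible sheaf on $Y_{0,\overline\BF_p}$ with finite Frobenius orbit descends to a Weil sheaf over a finite extension, uniquely up to a constant twist. So companions induce a Frobenius equivariant bijection between such geometric sheaves over $\Qb_{\ell_0}$ and over $\Qb_\ell$. Extend it additively. By the Chebotarev theorem and purity, it commutes with tensor products and pullbacks.

Fix a good prime $\ell_0$, and an arbitrary prime $\ell$. Declare a $\Qb_{\ell_0}$-representation admissible if it is continuous and semisimple, and has finite orbit under $\Gal(\overline K/K)$. Then (T1) holds, and Proposition \ref{p:gal} shows that all members of the sets $\QQ_r(S,m)$ are admissible.

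For each closed point $z$ of $\ZZ$, embed the strict henselization at $z$ in $\overline K$. A variety $Y$ spreads out over a dense open subset of $\ZZ$, with a relative normal crossings compactification. For $z$ in this subset, of characteristic $p$, there is a specialization surjection from $\hat\pi(Y)$ to the tame fundamental group of $Y_{\bar z}$. It is an isomorphism on the maximal prime-to-$p$ quotients, and it is compatible with morphisms and with the decomposition group at $z$ \cite[Exp. XIII]{SGA}.

The image of an admissible $W$ has an open pro-$\ell_0$ subgroup, so its order is prime to $p$ for almost all $p$. Hence for $z$ in a dense open subset, $W$ defines a tame sheaf on $Y_{\bar z}$ with finite Frobenius orbit. Its $\iota$-companion is tame. It pulls back to a continuous $\Qb_\ell$-representation $W_{z,\iota}$ of $\pi(Y)$. Each single instance of (T2) holds for $W\mapsto W_{z,\iota}$ on a dense open subset of $\ZZ$ which does not depend on $\iota$.

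\begin{prop}\label{p:comp}
Fix $S$ and $m$. There is a dense open subset of $\ZZ$ such that for all its closed points $z$ and all $\iota$, the map $W\mapsto W_{z,\iota}$ is a bijection
$$\QQ_r(S,m)_{\Qb_{\ell_0}}\to\QQ_r(S,m)_{\Qb_\ell}.$$
In particular, every prime is good.
\end{prop}

\begin{proof}
The map is injective where it is defined, and the two finite sets have the same cardinality. So it suffices to show that its values lie in the second set. Let $J$ be the set of $(z,\iota)$ for which this fails, and suppose that the projection of $J$ to $\ZZ$ is dense. Since $\ZZ$ is irreducible, there is an ultrafilter on $J$ containing the preimage of every dense open subset.

Let $\kk'$ be the corresponding ultrapower of $\Qb_\ell$. For any admissible $W$ on any variety, let $W'$ be the ultraproduct of the $W_{z,\iota}$. The groups $\pi(Y)$ are finitely generated, so irreducibility and isomorphism in a given dimension are first order conditions. By \L o\'s's theorem, $W\mapsto W'$ is a transport.

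If $W\in\QQ_r(S,m)_{\Qb_{\ell_0}}$, Theorem \ref{t:rec} now gives $W'\in\QQ_r(S,m)_{\kk'}$. Hence $W'\cong W_1\ot\kk'$ for some $W_1\in\QQ_r(S,m)_{\Qb_\ell}$, and $W_{z,\iota}\cong W_1$ on a set belonging to the ultrafilter. As there are finitely many $W$, this contradicts the definition of $J$.
\end{proof}

\subsection{Proof of Theorem II}
We first note that (A1) and (A2) can be checked generically.

\begin{lem}\label{l:ext}
Let $\BE_\ell$ be lisse sheaves on a smooth geometrically connected $\BQ$-variety. Suppose that for any two primes, condition {\rm(A1)} holds with the model replaced by a dense open subscheme, and that {\rm(A2)} holds on a dense open subvariety. Then {\rm(A1)} and {\rm(A2)} hold.
\end{lem}

\begin{proof}
After enlarging $M$, the open subscheme is dense in every fibre, and the sheaves extend to the model by purity of the branch locus. On a fibre, the $\iota$-companion of the semisimplification of $\BE_\ell$ and the semisimplification of $\BE_{\ell'}$ agree on a dense open subset. So they are isomorphic. Taking $\ell'=\ell$ and all $\iota$ shows that the Frobenius polynomials are rational, and then they are equal for $\ell$ and $\ell'$. Each constituent is a constant twist of a pure sheaf, so its weight can be read at one point. Finally, a lisse sheaf on a smooth geometrically connected variety which is de Rham at one point is de Rham at all points \cite{LZ}.
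\end{proof}

The universal configuration space is a fibre bundle over $Z(\BC)$ with the section $x$. So the \'etale fundamental group of $Z$, a quotient of $\Gal(\overline K/K)$, acts continuously on the completion of $B_n(\Sigma)$, extending the action of $\Gamma_g^n$. Statement (i) follows from Propositions \ref{p:gal} and \ref{p:comp}. By \eqref{e:blocks}, the action descends to $\BA_{r,n}\ot\BQ_\ell$ and defines a lisse sheaf on $Z$. It is unramified on a dense open subset of $\ZZ$, since inertia there acts trivially on the prime-to-$p$ quotient of $B_n(\Sigma)$.

Let $z$ be a closed point of a sufficiently small dense open subset, and $\mathrm{Fr}$ its Frobenius element. It permutes the factors of \eqref{e:blocks}. If $\mathrm{Fr}^a$ fixes $W$, then $W$ descends to a Weil sheaf on $C_n(\Sigma)_z$ over the extension of degree $a$. In this case $\mathrm{Fr}^a$ acts on $\End(W)$ as conjugation by the Frobenius $\Phi_W$ of that sheaf at $x$. Therefore
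$$\tr(\mathrm{Fr}^a\mid\BA_{r,n}\ot\BQ_\ell)=\sum_{W\text{ fixed by }\mathrm{Fr}^a}\tr(\Phi_W)\tr(\Phi_W^{-1}).$$
By Proposition \ref{p:comp}, every $\iota$ carries this sum for $\ell_0$ term by term to the sum for $\ell$. Taking $\ell=\ell_0$ shows that the trace is fixed by all automorphisms of $\Qb_{\ell_0}$, so it is rational. It is then independent of $\ell$, for every $a$. If $\mathrm{Fr}^a$ fixes all $W$, its eigenvalues are ratios of eigenvalues of the $\Phi_W$, which have absolute value one by purity. Lemma \ref{l:ext} gives (A1).

Now take a point of $Z$ over a finite extension $E$ of $\BQ_\ell$. The de Rham property can be checked after a finite extension, so we may assume that the Galois group of $E$ fixes every $W$. Each $W$ then descends projectively to the configuration space over $E$, and linearly after a further finite extension. By Petrov's theorem \cite{Pe}, a geometrically irreducible $\Qb_\ell$-local system on a smooth variety over $E$ is de Rham after twisting by a Galois character. Hence $\End(W)$ is de Rham, and so is its stalk at $x$. This proves (A2). \qed

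\section{Neutral representations of braid groups}\label{s:neutral}

We turn to Theorem \ref{t:rec}. Braids preserve the number of strands, so they do not directly record the morphisms $\one\to X\ot X^*$. In this section we show that many braid group representations occur only in the spaces $\Hom(\one,X^n)$. They will stand in for the unit object.

Fix a pair $(\A,X)$ and put $\delta=\FPdim X$. The image $A_n$ of $\kk[B_n]$ in $\End(X^n)$ is semisimple. Consider the category with objects $X^n$, endomorphism algebras $A_n$, and no morphisms between different degrees $n$. Let $\PP$ be its additive idempotent completion. It is a semisimple braided monoidal category with a twist, and it has a faithful braided functor $F:\PP\to\A$ which preserves twists.

The simple objects of degree $n$ correspond to the members $W$ of $\Irr(X,\Aff,n)$, and we use the same letter for both. Thus
\begin{equation}\label{e:dec}
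\Hom_\A(Y,X^n)=\bigoplus_W W\ot\Hom_\A(Y,FW).
\end{equation}
We call $W$ \emph{neutral} if $FW$ is a multiple of $\one$. We call it \emph{mixed} if $FW$ contains $\one$ and also another simple object. An object is \emph{transparent} if its double braiding with every object is trivial. Since $\A$ is modular and $X$ contains all simple objects, $W$ is neutral if, and only if, it is transparent in $\PP$.

\begin{lem}\label{l:mult}
The maximal length of $FW$, for $W$ simple of degree $n$, is $e^{o(n)}$.
\end{lem}

\begin{proof}
The length of $FW$ is the multiplicity of $W$ in $H_n=\bigoplus_Y\Hom(Y,X^n)$, where $Y$ runs over the simple objects. Let $D=X\boxtimes X$ in $\A\boxtimes\A^{\rm op}$, where the braiding of $\A^{\rm op}$ is given by the inverse morphisms. As a representation of $Br_n$, the space $\End(H_n)$ is the sum of the $\Hom(E,D^n)$ over the simple objects $E$. Let $I_n\subset D^n$ be the largest subobject fixed by $Br_n$, and $s_n$ its length. Then $s_n=\dim\End_{Br_n}(H_n)$ bounds all the multiplicities.

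Fix $m$ and put $s=s_m$. The object $I_{mj}$ lies in the part of $I_m^{\ot j}$ fixed by $Br_j$. Also $I_m\subset D\ot\kk^s$, because $D$ contains every simple object. Hence
$$s_{mj}\le\sum_E\dim\big(\Hom(E,D^j)\ot(\kk^s)^{\ot j}\big)^{Br_j}.$$
The group $Br_j$ permutes the standard basis of $(\kk^s)^{\ot j}$ with at most $(j+1)^s$ orbits. Each orbit contributes at most the length of $D^j$, which is at most $\delta^{2j}$. Since $I_{mj+i}\subset I_{mj}\ot D^i$, we get $\limsup s_n^{1/n}\le\delta^{2/m}$. Now let $m\to\infty$.
\end{proof}

\begin{lem}\label{l:mixed}
The sum of the dimensions of the mixed representations of degree $n$ is at most $\delta(\delta-\delta^{-1})^n$.
\end{lem}

\begin{proof}
Let $Y\not\cong\one$ be simple. Then $\varphi=c^2_{Y,X}-\id$ is non-zero. Put $J_0=Y$, and for $n\ge1$ put
$$J_n=\bigcap_{\beta\in B_n}\ker\big((\varphi\ot\id)(\id_Y\ot\beta)\big)\subset Y\ot X^n.$$
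Let $i$ be the inclusion of $J_n$. Then $J_{n+1}$ is contained in the kernel of
$$h=(\varphi\ot\id)(\id_Y\ot c_{X^n,X})(i\ot\id_X):J_n\ot X\to Y\ot X\ot X^n.$$
The trace form is non-degenerate and $Y$ is simple, so there is $\psi\in\End(Y\ot X)$ such that the partial trace of $\psi\varphi$ over $X$ is $\id_Y$. The partial trace of $(\id_Y\ot c_{X^n,X}^{-1})(\psi\ot\id)h$ over the last factor $X$ is then $i$. Thus the monomorphism $i$ factors through $\operatorname{im}(h)\ot X^*$, and $\FPdim\operatorname{im}(h)\ge\delta^{-1}\FPdim J_n$. It follows that
$$\FPdim J_n\le(\delta-\delta^{-1})^n\FPdim Y.$$

Suppose that $FW$ contains $\one$ and $Y^*$. The relations $\tau_n=1$ and $\tau_1\ot1=1\ot\tau_{n-1}$ hold on $\Hom(\one,X^n)$, and hence on $W$. But $W$ also embeds in $\Hom(\one,Y\ot X^n)$. There $\tau_n$ acts as $\theta_Y$, and $1\ot\tau_{n-1}$ acts as $\theta_{Y\ot X}=c^2_{Y,X}(\theta_Y\ot\theta_X)$. So $\varphi\ot\id$ annihilates this copy of $W$. Being stable under $B_n$, the copy lies in $\Hom(\one,J_n)$. Summing over $Y$ proves the lemma.
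\end{proof}

\begin{prop}\label{p:neutral}
For every simple $P\in\PP$ and all large $n$, the object $P\ot X^n$ has a neutral simple summand.
\end{prop}

\begin{proof}
The dimension of $\Hom_\A(\one,FP\ot X^n)$ is at least the length of $FP\ot X^{n-1}$, which is at least $\delta^{n-2}$. This dimension equals $\sum_W[P\ot X^n:W]\dim\Hom_\A(\one,FW)$, and $[P\ot X^n:W]\le\dim W$. By the two lemmas, the mixed $W$ contribute $e^{o(n)}(\delta-\delta^{-1})^n=o(\delta^n)$. So some neutral $W$ contributes.
\end{proof}

\section{Recognition of modular categories}\label{s:rec}

In this section we prove Theorem \ref{t:rec}. We transport $\PP$, make the result rigid, and then make it modular. The surface $\Sigma$ enters only in the last step.

\subsection{The transported category}
Let $A_n'=\prod_W\End(W')$, where $W$ runs over $\Irr(X,\Aff,n)$. By (T2), it is a quotient of $\kk'[B_n]$. The inclusion $B_a\times B_b\to B_{a+b}$ is induced by a $K$-morphism followed by a cabling. By Lemma \ref{l:cable}, the restriction of $W'$ is a sum of representations $W_1'\boxtimes W_2'$, with the same multiplicities as for $W$. So juxtaposition of braids induces homomorphisms $A_a'\ot A_b'\to A'_{a+b}$.

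The algebras $A_n'$ therefore define a semisimple braided monoidal category $\PP'$ with a twist, generated by an object $X'$. Its axioms are inherited from framed braids. The bijection $W\mapsto W'$ of simple objects preserves the fusion rules.

The twist $\theta_W$ of a simple object is the scalar by which $\tau_n$ acts. It is the character of $\pi(\mathbb G_m)$ occurring in a pullback of $W$. By (T2), the scalars $\theta_W$ and the scalars $\theta_{W'}$ satisfy the same multiplicative relations. The double braiding acts on a summand $W$ of $W_1\ot W_2$ by $\theta_W/\theta_{W_1}\theta_{W_2}$. Hence $W'$ is transparent if, and only if, $W$ is neutral, and in that case $\theta_{W'}=1$.

The symmetric group acts on the tensor powers of a transparent object, so its exterior powers are defined.

\begin{lem}\label{l:wedge}
If $W$ is neutral, then $\bigwedge^jW\in\PP$ corresponds to $\bigwedge^jW'\in\PP'$.
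\end{lem}

\begin{proof}
Let $W$ have degree $m$ and dimension $u$ as a representation, and let $j\ge2$. The multiplicity of $W_1$ in $\bigwedge^jW$ is the multiplicity of $W^{\boxtimes j}\ot\sgn$ in the pullback of $W_1$ to $B_m^j\rtimes Br_j$. The same holds in $\PP'$, and Lemma \ref{l:cable} applies to this pullback.

Let $R$ be an irreducible constituent of the pullback. It restricts to $W^{\boxtimes j}$ on $B_m^j$ if, and only if, $R'$ restricts to $W'^{\boxtimes j}$. In that case $R=W^{\boxtimes j}\ot\chi$ and $R'=W'^{\boxtimes j}\ot\chi_1$, for characters $\chi,\chi_1$ of $Br_j$. Giving all points the same rational decoration is a $K$-morphism which induces the inclusion of $Br_j$. Pulling back further to ordered configurations shows that $\chi$ factors through the symmetric group exactly when $\chi_1$ does. Suppose that they do. The $Br_j$-invariants of $R$ have dimension $\binom{u+j-1}{j}$ if $\chi=1$, and $\binom uj$ if $\chi=\sgn$. These numbers are different, and the transport preserves the dimension of the invariants. So $\chi=\sgn$ if, and only if, $\chi_1=\sgn$.
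\end{proof}

\subsection{Rigidity}\label{ss:rigid}
Call an object $L\in\PP$ a \emph{line} if it has positive degree and $FL\cong\one$. Lines are simple, and products of lines are lines. If $U$ is neutral of positive degree and $FU\cong\one^{\oplus d}$, then $\det U=\bigwedge^dU$ is a line. So lines exist by Proposition \ref{p:neutral}.

For every line $L_1$ we have $\dim\End_\PP(X\ot L_1)\le\dim\End_\A(X)$. Choose $L_1$ for which the left side is maximal, and write $X\ot L_1=\bigoplus_sP_s$ with $P_s$ simple. By maximality, $P_s$ stays simple after tensoring with any line. Choose a neutral simple summand $U_s$ of some $P_s\ot X^n$, and put
$$L_0=L_1\ot\bigotimes_s\det U_s,\qquad L=L_0\ot L_0.$$
For each $s$, the line $L$ is a summand of $P_s\ot Q_s$ for some $Q_s$. Since $L_0$ is transparent and $L_0\ot L_0$ is simple, $c_{L_0,L_0}=\pm\id$. Hence $c_{L,L}=\id$. All of this holds for $L'$ in $\PP'$ too.

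We now identify $L$ with the unit. For homogeneous $P,Q\in\PP$ set
$$\Hom_\TT(P,Q)=\varinjlim\Hom_\PP(P\ot L^i,Q\ot L^j).$$
The limit is over the $(i,j)$ for which the two degrees agree, and the transition maps are $f\mapsto f\ot\id_L$. Since $L$ is transparent with $c_{L,L}=\id$ and $\theta_L=1$, factors $L$ can be moved past all other factors without ambiguity. So the tensor product, braiding and twist pass to these morphisms. Let $\TT$ be the additive idempotent completion. An isomorphism $FL\cong\one$ extends $F$ to a braided functor $\TT\to\A$, which is faithful. Define $\TT'$ from $\PP'$ and $L'$ in the same way.

The transition maps are injective, and the dimensions are bounded by $\dim\Hom_\A(FP,FQ)$. So the limits stabilize, and $\TT$ is semisimple. Its simple objects are the $W$ for which every $W\ot L^i$ is simple, with $W$ and $W\ot L$ identified. These statements depend only on the fusion rules of $\PP$. Therefore $\TT'$ is also semisimple, has the same fusion rules as $\TT$, and receives a faithful functor from $\PP'$.

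We use the following theorem of Etingof and Penneys \cite{EP}. Let $P$ be a simple object of a semisimple braided category with simple unit. If $\one$ is a summand of $Q\ot P$ for some $Q$, and $\dim\End(P^n)<n!$ for some $n$, then $P$ has a dual.

The objects $P_s$ and $P_s'$ satisfy the first condition by the choice of $L$. They satisfy the second because $\dim\End_\A((FP_s)^n)$ grows at most exponentially. As $L_1$ and $L_1'$ have become invertible, $X$ and $X'$ have duals. Hence $\TT$ and $\TT'$ are rigid. Dual simple objects have equal twists in $\TT$, as we see by applying $F$, and therefore in $\TT'$. So both are ribbon categories.

\begin{lem}\label{l:trans}
If $P\in\TT$ is simple and $FP$ contains $\one$, then $P$ is transparent and $FP$ is a multiple of $\one$.
\end{lem}

\begin{proof}
Let $f:FP\to\one$ be non-zero, and let $\psi\in\End_\TT(P\ot X)$. The partial trace of $(c^2_{P,X}-\id)\psi$ over $X$ is a scalar. It is annihilated by $f$, since $(f\ot\id)c^2_{FP,X}=f\ot\id$. So it is zero for all $\psi$. The trace form of $\TT$ is non-degenerate, and hence $c^2_{P,X}=\id$. Both assertions follow.
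\end{proof}

\subsection{The modular category $\A'$}
Let $U$ be a transparent simple object of $\TT$, with $FU\cong\one^{\oplus d}$. By Lemma \ref{l:wedge}, $\bigwedge^{d+1}U'=0$ and $\bigwedge^dU'\ne0$. By Deligne's criterion \cite[Thm. 7.1]{De4}, the transparent objects of $\TT'$ form a Tannakian category, in which $U'$ has dimension $d$. This category is semisimple and countably generated, and $\kk'$ is algebraically closed. So it is the category of representations of a pro-reductive group $G$. Let $O$ be the regular algebra of $G$, a commutative algebra among the ind-objects of $\TT'$.

Following \cite{Br,Mu}, let $\A'$ be the idempotent completion of the category of free $O$-modules. Thus, for $P,Q\in\TT'$,
$$\Hom_{\A'}(P,Q)=\Hom_{\TT'}(P,Q\ot O).$$
This is the $G$-module underlying the transparent part of $Q\ot P^*$, and its invariants are $\Hom_{\TT'}(P,Q)$. Since $O$ is transparent with trivial twist, $\A'$ is a ribbon category with simple unit. Each transparent object of $\TT'$ becomes a multiple of $\one$ in $\A'$.

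\begin{prop}\label{p:pair}
$(\A',X')$ is a pair of the same size as $(\A,X)$.
\end{prop}

\begin{proof}
For $P\in\TT'$, the radical of $\End_{\A'}(P)$ is stable under $G$. If it were non-zero, an irreducible submodule would give a non-zero morphism $f:P\ot U'\to P$ of $\TT'$ lying in the radical of $\A'$. But $\TT'$ is semisimple, so some composite $hf$ is a non-zero idempotent, which is impossible. Hence $\A'$ is semisimple.

Let $P\in\TT$ be simple. Then $F(P\ot X^*)$ contains $\one$. By Lemma \ref{l:trans}, $P$ is a summand of $U\ot X$ with $U$ transparent. The same is then true in $\TT'$. So every simple object of $\A'$ occurs in $X'$, and $\A'$ is a fusion category. Lemma \ref{l:trans} also gives
$$\dim\End_\A(X)=\sum_U[X\ot X^*:U]\dim\Hom_\A(\one,FU)=\dim\End_{\A'}(X'),$$
where $U$ runs over the transparent simple objects of $\TT$.

Finally, the projection onto the largest transparent summand of $X'$ in $\A'$ is fixed by $G$. So this summand comes from a transparent object of $\TT'$, and is a multiple of $\one$. Therefore $\A'$ is modular.
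\end{proof}

The functor $\PP'\to\A'$ is faithful, so $A_n'$ embeds in $\End_{\A'}(X'^n)$. This proves Theorem \ref{t:rec} for $S=\Aff$.

\subsection{Surfaces}
Let $M_n=(V_n)'$. Let $B_{1,b}(\Sigma)\subset B_{1+b}(\Sigma)$ be the stabilizer of the first strand. Cabling this strand gives a homomorphism $B_m\times B_{1,b}(\Sigma)\to B_{m+b}(\Sigma)$, along which $V_{m+b}$ pulls back to $\bigoplus_WW\boxtimes V(FW,X,\dots,X)$. Forgetting the first point is a $K$-morphism. So Lemma \ref{l:cable} and (T2) show that $M_{m+b}$ pulls back to
\begin{equation}\label{e:surf}
\bigoplus_{W\in\Irr(X,\Aff,m)}W'\boxtimes R_{W,b},
\end{equation}
and that if $FW\cong\one^{\oplus d}$, then $R_{W,b}$ is the pullback of $M_b^{\oplus d}$ from $B_b(\Sigma)$. From this we build a functor on $\Sk(\A')$ in three steps.

First we define a functor $N$ on $\Sk(\PP')$ which sends $n$ points labelled $X'$ to $M_n$. A point labelled by a summand of $X'^m$ is replaced by a cluster of $m$ points, to which the corresponding idempotent is applied. Coupons act by linear combinations of braids. Apart from isotopy of braids, the only relations in $\PP'$ are the kernels of the maps $\kk'[B_m]\to A_m'$. These act as zero by \eqref{e:surf}, so $N$ is well defined.

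The value of $N$ on a graph depends on a strand with transparent label only through its two ends. Indeed, two routes for the strand can be made to agree near the heights of all coupons. Between these heights they differ by a braid which becomes trivial when the strand is forgotten. Such a braid acts trivially on $R_{W,b}$.

Secondly, \eqref{e:surf} with $W=L$ allows us to choose a $B_b(\Sigma)$-isomorphism $R_{L,b}\cong M_b$ for each $b$. The choices are arbitrary. They give a natural isomorphism $N(L'\sqcup P)\cong N(P)$, for $P\in\Sk(\PP')$, which deletes a point labelled $L'$. A coupon of $\TT'$ is represented by a morphism $P\ot L'^i\to Q\ot L'^j$ of $\PP'$. Let it act by creating $i$ such points, applying the morphism, and deleting $j$ such points. Since the routes of $L'$-strands do not matter and $c_{L',L'}=\id$, every permutation of the points labelled $L'$ acts trivially. So the order of creations and deletions does not matter. It follows that the action is independent of the representative, that it respects composition and tensor products, and that coupons in disjoint discs commute. Thus $N$ extends to $\Sk(\TT')$. The routes of transparent strands still do not matter.

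Thirdly, put $\widetilde N(P)=N(P\sqcup O)$, with the extra point placed anywhere. A coupon of $\A'$ is a morphism $P\to Q\ot O$. Let it act by applying this morphism, leading the new $O$-strand to the extra point, and multiplying. Associativity of $O$ shows that composition is respected. Commutativity shows that tensor products are respected and that coupons in disjoint discs commute. Hence $\widetilde N$ is a functor on $\Sk(\A')$.

Since $\one$ is a summand of $O$, the $B_n(\Sigma)$-module $M_n$ is a summand of the value of $\widetilde N$ on $n$ points labelled $X'$. By Section \ref{ss:skein}, $\widetilde N$ annihilates the same morphisms as the functor of conformal blocks of $\A'$. So every element of $\kk'[B_n(\Sigma)]$ which acts as zero on the conformal blocks of $(\A',X')$ acts as zero on $M_n$. Therefore all constituents of $M_n$ lie in $\Irr(X',\Sigma,n)$. This completes the proof of Theorem \ref{t:rec}. \qed

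\section{Mapping class groups}\label{s:mcg}

In this section we prove Theorem I by expressing Dehn twists through braids with extra strands. Let $\A$ be a modular category of rank $r$ over $\BC$, and let $X=\bigoplus_iX_i$ be the sum of its simple objects, with dimensions $d_i$. The projective representation $V_n$ of $\Gamma_g^n$ is the sum of the quantum representations for all simple labels. Let $L$ and $\TT$ be as in Section \ref{ss:rigid}.

Let $m$ be the degree of a power $L^j$. Place a cluster of $m$ extra points in a small disc around the first marked point, which $\Gamma_g^n$ fixes pointwise. This defines a homomorphism $\Gamma_g^n\to\Gamma_g^{n+m}$. Let $Q$ be the image of $\BC[B_{n+m}(\Sigma)]$ in $\End(V_{n+m})$, and $e\in Q$ an idempotent which cuts out $L^j$ in the cluster. Then $e$ commutes with $\Gamma_g^n$, and $eV_{n+m}\cong V_n$ since $FL\cong\one$.

\begin{lem}\label{l:dehn}
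For all large $j$, the algebra $eQe\subset\End(V_n)$ contains the operators of $\Gamma_g^n$.
\end{lem}

\begin{proof}
The group $\Gamma_g^n$ is generated by finitely many Dehn twists. Up to a scalar and inversion, the twist along a curve $\gamma$ acts as the curve $\gamma$ labelled by $X$, with one coupon $\theta_X\circ d$, where $d=\bigoplus_id_i\id_{X_i}$ (see \cite{BK,Tu}).

This coupon belongs to $\TT$. Indeed, by Lemma \ref{l:trans}, $F$ sends the projection onto the transparent part of $X\ot X^*$ to the projection onto its $\one$-isotypic part. The partial trace of the latter is $d^{-1}$, so $d\in\End_\TT(X)$.

Hence each generator acts by a morphism of $\Sk(\TT)$. Every coupon of this morphism is a morphism of $\PP$ which absorbs and emits some $L$-strands. For large $j$ these strands can be drawn from the cluster and returned to it, without changing the action on conformal blocks. Degrees are preserved, so the cluster ends with $j$ strands again. The resulting graph is an element of $eQe$.
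\end{proof}

\begin{proof}[Proof of Theorem I]
There are finitely many modular categories of rank $r$, so we can choose one $m$ for which Lemma \ref{l:dehn} holds for all of them. Let $\BE$ be the pullback of $\BA_{r,n+m}$ along $\Gamma_g^n\to\Gamma_g^{n+m}$.

Carry out the construction in Lemma \ref{l:cable} on the universal curve over $\MM_g^n$, with ordered points. Use the marked points as centres and $(m+1,1,\dots,1)$ as the cluster sizes. Take $N$ divisible by the orders of the twists of all modular categories of rank at most $r$. We obtain smooth $\BQ$-varieties $U\subset\overline U$ and a morphism $U\to\MM_g^{n+m}$. A rational choice of decorations gives a morphism $\MM_g^n\to\overline U\setminus U$.

The loop around $t=0$ acts on $\BA_{r,n+m}$ as conjugation by the $N$-th power of the product of the cluster twists, and so acts trivially. Hence the sheaves of Theorem II, pulled back to $U$, extend to $\overline U$. They form a compatible system of weight zero there by Lemma \ref{l:ext}. Its pullback to $\MM_g^n$ has underlying local system $\BE$.

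The representation $\BE\ot\BC$ of $\Gamma_g^n$ is semisimple, since it embeds in a sum of endomorphism spaces of quantum representations. It has $Q$ as a quotient, and $eQe$ is a subrepresentation of $Q$. By Lemma \ref{l:dehn}, $eQe$ contains the algebra spanned by the operators of $\Gamma_g^n$ on $V_n$. This algebra is the product of the $\End(W)$ over the distinct irreducible constituents $W$, with $\Gamma_g^n$ acting by conjugation. So each $\End(W)$ is a summand of $\BE\ot\BC$.
\end{proof}

\begin{cor}\label{c:p}
Let $W$ be as in Theorem I, and fix an isomorphism $\BC\cong\Qb_\ell$. For almost all primes $p$, the local system $\End(W)$ specializes to a lisse sheaf on $\MM_g^n$ over $\overline\BF_p$, whose pullback to every smooth curve is of geometric origin.
\end{cor}

\begin{proof}
For almost all $p$, the geometric monodromy group of $\BE_\ell$ has order prime to $p$ and is unchanged by specialization. So $\End(W)$ specializes to a geometric summand of a pure sheaf defined over $\BF_p$. By Lafforgue's construction of the Langlands correspondence \cite{La}, irreducible lisse sheaves on a curve over a finite field are of geometric origin up to a constant twist.
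\end{proof}

In genus one, \cite{DLN} describes the Galois action on each category separately, and the level is controlled by the Frobenius--Schur exponent. We end by asking whether these two refinements persist.

\begin{q}
Does every modular category give, by itself, a compatible system over some number field?
\end{q}

\begin{q}
Do the $\ell$-adic conformal blocks of $\A$ have good reduction at every prime $p\ne\ell$ which does not divide the Frobenius--Schur exponent of $\A$?
\end{q}

\end{document}
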